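\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts,times,hyperref}

\title{The strength of the semidefinite programming bounds for spherical codes in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{defi}{Definition}[section]
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{remark}[defi]{Remark}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\Sn}{S^{n-1}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\SDP}{\operatorname{SDP}}
\newcommand{\K}{{\mathcal{K}}}

\begin{document}

\begin{abstract}
C.~Bachoc and F.~Vallentin strengthened the linear programming bound
for spherical codes by semidefinite constraints on triples of points.
We determine how their bound grows with the dimension $n$. At every
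fixed acute angle it has the same exponential rate as the linear
programming bound, and so has its extension to $k$ points whenever
$k=e^{o(n)}$. For the kissing number all these bounds are
$2^{(0.39660\ldots+o(1))n}$. We also prove that at the parameters of a
tight spherical design of fixed even strength, the three-point bound
equals the linear programming bound exactly once $n$ is large.
\end{abstract}

\maketitle

\section{Introduction}

How many points can be placed on the unit sphere $\Sn$ if their
pairwise inner products must not exceed $s$? We call the answer
$A(n,s)$. The case $s=1/2$ is the kissing number $\tau_n$.

The classical upper bound for $A(n,s)$ is the optimum $\LP(n,s)$ of
the linear program of P.~Delsarte, J.M.~Goethals and J.J.~Seidel
\cite{DGS}. Following work of A.~Schrijver on binary codes \cite{Sch},
C.~Bachoc and F.~Vallentin \cite{BV} added semidefinite constraints on
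triples of points, and lowered the upper bounds for $\tau_n$ in
dimensions $5,6,7,9,10$. Their program is the case $k=3$ of a hierarchy
of $k$-point bounds; see O.R.~Musin \cite{M}, and D.~de Laat,
F.C.~Machado, F.M.~de Oliveira Filho and F.~Vallentin \cite{LMOV}.
These programs are solved by computer, one dimension at a time. This
leaves open whether they are substantially stronger than the linear
program when $n$ is large.

The linear program itself is now understood. G.A.~Kabatiansky and
V.I.~Levenshtein \cite{KL} derived $\tau_n\le2^{(0.401+o(1))n}$ from
it, and A.~Samorodnitsky \cite{Sam} proved a lower bound for its
optimum. In 2026 the exponent of \cite{KL} was improved in
\cite[Ch.~2]{OAI}, and A.~Salmon \cite[Th.~1.1]{Sal} then showed that
\begin{equation}\label{salmon}
\lim_{n\to\infty}\tfrac1n\ln\LP(n,s)=F(s)\qquad\text{for }0<s<1.
\end{equation}
The function $F$ is given parametrically by
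\[
s=\frac{K-E}{\kappa K},\qquad
F(s)=\frac12+\frac12\ln\frac K\pi+\frac14\ln\kappa
+\frac{K\big((1+\kappa^2)K'-2E'\big)}{2\pi},
\]
where $K,E$ are the complete elliptic integrals of modulus
$\kappa\in(0,1)$ and $K',E'$ are those of the complementary modulus.
One has $F(1/2)=0.2749027\ldots=(0.39660\ldots)\ln2$.

In this paper we find the corresponding limit for the semidefinite
programs. Let $\SDP_k(n,s)$ be the $k$-point bound, with no restriction
on the degrees of the polynomials involved (Definition~\ref{def}).

\begin{theorem}\label{main}
Let $0<s<1$ and $R<F(s)$. There is $c>0$ such that, for all large $n$,
\[
\SDP_k(n,s)\ge e^{nR}\qquad\text{for }2\le k\le e^{cn}.
\]
Consequently $\frac1n\ln\SDP_k(n,s)\to F(s)$ whenever
$2\le k=k(n)\le e^{o(n)}$.
\end{theorem}

So a $k$-point proof that lowers the exponent $0.39660\ldots$ for the
kissing number by any fixed amount needs exponentially large $k$.

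Our second result is exact. Let $P_j^n$ be the Gegenbauer polynomial of
degree $j$ for $\Sn$ with $P_j^n(1)=1$, and let $h_j^n$ be the dimension
of the space of spherical harmonics of degree $j$.

\begin{theorem}\label{exact}
Fix an integer $e\ge2$ and let $s_{n,e}$ be the largest zero of
$\sum_{j=0}^e h_j^nP_j^n$. For all large $n$,
\[
\SDP_3(n,s_{n,e})=\LP(n,s_{n,e})=\binom{n+e-1}{e}+\binom{n+e-2}{e-1}.
\]
\end{theorem}

These are the parameters of a tight spherical $2e$-design. For $e\ge3$
and $n\ge3$ no such design exists, by a theorem of E.~Bannai and
R.M.~Damerell \cite{BD}. The three-point bound does not detect this in
high dimensions.

Both theorems describe the limits of a method. They give no new upper
bound for $\tau_n$ itself. They also do not cover the Lasserre
hierarchy of \cite{LV}, whose matrices are indexed by sets of several
points.

To be more precise about the proofs, in each case we construct
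correlation functions that satisfy all the constraints although they
need not come from a code. For Theorem~\ref{main} we first solve the
linear program, at its optimal rate, with a pair correlation function
that is exponentially close to $1$ at \emph{every} allowed inner
product. We obtain it by duality from a mass concentration estimate.
That estimate is due to Salmon \cite{Sal}, who built on
\cite[Ch.~1]{OAI}, and it is our one deep input. We then multiply this
function over all pairs of points. Such products are Kirkwood's
superposition approximation \cite{Kir}, and they reflect the
decorrelation principle of S.~Torquato and F.H.~Stillinger \cite{TS}.
U.~Feige and R.~Krauthgamer \cite{FK} used solutions of product form to
analyze the Lov\'asz--Schrijver hierarchy on random graphs. For
Theorem~\ref{exact} we take the intersection numbers that a tight design
would have according to \cite{DGS}, and we prove that they satisfy the
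semidefinite constraints of every degree.

The paper is organized as follows: Section~\ref{review} sets up the
bounds. Section~\ref{bounded} constructs the bounded solution of the
linear program, and Section~\ref{lift} extends it to $k$ points and
proves Theorem~\ref{main}. Section~\ref{tight} proves
Theorem~\ref{exact}.

\section{Review of the LP and SDP Methods}\label{review}

Let $\sigma$ be the uniform probability measure on $\Sn$, and let $\nu$
be the distribution of $x\cdot y$ for independent uniform points $x,y$.
We write $P_j$ for $P_j^n$. If $h$ is a bounded Borel function on
$[-1,1]$, the integral operator on $L^2(\sigma)$ with kernel
$h(x\cdot y)$ acts on the harmonics of degree $j$ as multiplication by
\[
\hat h(j)=\int hP_j\,d\nu
\]
(the Funk--Hecke formula). The number $\LP(n,s)$ is the infimum of
$f(1)$ over the polynomials $f=\sum a_jP_j$ with $a_0=1$, $a_j\ge0$, and
$f\le0$ on $[-1,s]$.

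A \emph{code} is a finite set $C\subset\Sn$ with $x\cdot y\le s$ for all
distinct $x,y\in C$. A \emph{statistic of order $k$} is a function on
codes of the form
\[
\Phi(C)=\sum_{S\subset C,\ |S|\le k}\phi(S),
\]
with $\phi$ bounded and Borel. By M\"obius inversion, $\Phi$ determines
$\phi$. Adjoin an isolated point $*$ to the sphere. Let $\K_k$ be the
convex cone generated by the following two kinds of statistics.
\begin{enumerate}
\item[(a)] The statistics of order $k$ with $\phi\ge0$.
\item[(b)] For $0\le q\le k-2$, the statistics
\[
\Phi(C)=\sum_{Q\subset C,\ |Q|=q}\ \sum_{x,y\in C\cup\{*\}}T_Q(x,y).
\]
Here each $T_Q$ is a continuous positive semidefinite kernel on
$\Sn\cup\{*\}$, and $T_Q(x,y)$ is bounded and Borel in $(Q,x,y)$.
\end{enumerate}
Every member of $\K_k$ is nonnegative on all codes.

\begin{defi}\label{def}
For $k\ge2$, let $\SDP_k(n,s)$ be the infimum of the numbers $B$ such
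that $B-|C|$ or $B|C|-|C|^2$ belongs to $\K_k$.
\end{defi}

We allow both normalizations because both occur in the literature on
$k$-point bounds; compare \cite{BV,M,LMOV}. If $f$ is feasible for the
linear program, then
\[
f(1)|C|-|C|^2=\sum_{x,y\in C}\big(f(x\cdot y)-1\big)
+\sum_{x\ne y}\big(-f(x\cdot y)\big)\in\K_2.
\]
Hence
\begin{equation}\label{chain}
A(n,s)\le\SDP_k(n,s)\le\LP(n,s).
\end{equation}

\begin{proposition}\label{BVcontained}
Every feasible solution of the program in \cite[Th.~4.2]{BV}, of any
degree $d$, has objective value at least $\SDP_3(n,s)$.
\end{proposition}

\begin{proof}
In the notation of \cite{BV}, a feasible solution consists of numbers
$a_j\ge0$ and positive semidefinite matrices $(b_{ij})$ and $F_j$. Its
value is $B=1+\sum a_j+b_{11}+\langle F_0,S_0^n(1,1,1)\rangle$. Put
\begin{align*}
\Phi(C)={}&\sum_{x,y\in C}\sum_j a_jP_j(x\cdot y)
+\sum_{z\in C}\big(b_{11}+2b_{12}(|C|-1)+b_{22}(|C|-1)^2\big)\\
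&+\sum_{z\in C}\sum_{x,y\in C}\sum_j
\langle F_j,Y_j^n(z\cdot x,z\cdot y,x\cdot y)\rangle .
\end{align*}
The first sum is of kind (b) with $q=0$, and the last with $q=1$. The
middle one is of kind (b) with $q=1$ and kernel $w(x)^t(b_{ij})w(y)$,
where $w(*)=(1,-1)^t$ and $w(x)=(0,1)^t$ for $x\in\Sn$.

In the last sum $Y_j^n$ may be replaced by its symmetrization $S_j^n$.
Then each point of $C$ contributes $B-1$ to $\Phi$. By the two
inequality constraints of the program, each ordered pair of distinct
points contributes at most $-1$, and each ordered triple of distinct
points at most $0$. So $B|C|-|C|^2-\Phi$ is of kind (a).
\end{proof}

Our lower bounds come from weak duality, in the following form.

\begin{lemma}\label{weak}
Let $N>0$ and let $L$ be a linear functional on the statistics of order
$k$ which is nonnegative on $\K_k$. If $L(1)=1$ and $L(|C|)=N$, then
$\SDP_k(n,s)\ge N$.
\end{lemma}

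\begin{proof}
If $B-|C|\in\K_k$, then $B\ge N$. The statistic $(|C|-N)^2$ is of kind
(b), so $L(|C|^2)\ge N^2$. Hence $B|C|-|C|^2\in\K_k$ also implies
$B\ge N$.
\end{proof}

By Mercer's theorem, each kernel $T_Q$ is a uniformly convergent sum of
kernels $\varphi(x)\varphi(y)$ with $\varphi$ real and continuous. So
for a fixed $Q$ it will suffice to test these.

\section{A Bounded Solution of the Linear Program}\label{bounded}

We first state what we use from \cite{Sal}. Let $n\ge4$. For
$\lambda\in\C$ put
\[
\Xi_n(\lambda)=\frac1n\ln\sup_{j\ge0}
\Big|\int P_j(t)e^{n\lambda t}\,d\nu(t)\Big|.
\]
For $R\ge0$ let $V_{n,R}$ be the upper semicontinuous envelope of the
supremum of all subharmonic functions on $\C$ that lie below
$\min\{|\operatorname{Re}\lambda|,\ R+\Xi_n(\lambda)\}$. For $a>0$
define $Z_{n,R}(a)\ge0$ by
\[
Z_{n,R}(a)^2=\frac n\pi\int_\R e^{2nV_{n,R}(a+iy)}\,dy.
\]

\begin{theorem}[Salmon \cite{Sal}]\label{obstacle}
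If $0<s<1$ and $0\le R<F(s)$, then there is $a>0$ with
\[
\limsup_{n\to\infty}\tfrac1n\ln Z_{n,R}(a)<as.
\]
\end{theorem}

This is the estimate from which the lower bound in \eqref{salmon} is
derived. In the notation of \cite[Sec.~3]{Sal}, the left side is at most
$m_R(a)$, and the solution of the obstacle problem in that paper gives
$c(R)=\inf_{a>0}m_R(a)/a<s$.

For a real polynomial $f=\sum a_jP_j$ we write
\[
\|f\|_1=\int|f|\,d\nu,\qquad\|f\|_*=\sum_j|a_j|.
\]
Salmon states his concentration lemma for polynomials with nonnegative
coefficients. We need it for arbitrary signs, so we repeat his argument.

\begin{lemma}\label{mass}
Let $0<s<1$ and $0\le R<F(s)$. There is $c>0$ such that, for all large
$n$ and all real polynomials $f$,
\[
\int_{|t|>s}|f|\,d\nu\le e^{-cn}\int_{|t|\le s}|f|\,d\nu+e^{-nR}\|f\|_*.
\]
\end{lemma}

\begin{proof}
If $\|f\|_*\ge e^{nR}\|f\|_1$, the inequality is clear. Assume
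$\|f\|_*<e^{nR}\|f\|_1$, and consider the entire function
$\Lambda(\lambda)=\int f(t)e^{n\lambda t}\,d\nu(t)$. It satisfies
\[
|\Lambda(\lambda)|\le\|f\|_1e^{n|\operatorname{Re}\lambda|}
\qquad\text{and}\qquad
|\Lambda(\lambda)|\le\|f\|_*e^{n\Xi_n(\lambda)}.
\]
So the subharmonic function $\frac1n\ln(|\Lambda|/\|f\|_1)$ is at most
$V_{n,R}$.

Take $a$ from Theorem~\ref{obstacle}, and let $r(t)$ be the density of
$e^{nat}f(t)\,d\nu(t)$ with respect to Lebesgue measure. By Plancherel's
theorem,
\[
\int_{-1}^1r(t)^2\,dt=\frac n{2\pi}\int_\R|\Lambda(a+iy)|^2\,dy
\le\tfrac12\|f\|_1^2\,Z_{n,R}(a)^2.
\]
The Cauchy--Schwarz inequality now gives
\[
\int_{t>s}|f|\,d\nu\le e^{-nas}\int_{-1}^1|r(t)|\,dt
\le e^{-nas}Z_{n,R}(a)\,\|f\|_1.
\]
The polynomial $f(-t)$ has the same two norms as $f$, so the same bound
holds for $t<-s$. Hence
$\int_{|t|>s}|f|\,d\nu\le\frac12e^{-cn}\|f\|_1$ for large $n$, where
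$c>0$ does not depend on $f$. Split $\|f\|_1$ into the integrals over
$|t|>s$ and $|t|\le s$, and absorb the first into the left side.
\end{proof}

\begin{proposition}\label{h}
With $s,R,c$ as in Lemma~\ref{mass} and $n$ large, there is a Borel
function $h$ on $[-1,1]$ such that
\[
h(t)=-1\ \text{ for }|t|>s,\qquad
|h(t)|\le e^{-cn}\ \text{ for }|t|\le s,\qquad
|\hat h(j)|\le e^{-nR}\ \text{ for all }j\ge0.
\]
\end{proposition}

\begin{proof}
Equip $L^1([-s,s],\nu)\oplus\ell^1$ with the norm
$e^{-cn}\|\cdot\|_{L^1}+e^{-nR}\|\cdot\|_{\ell^1}$. Embed the real
polynomials in this space by $f\mapsto(f|_{[-s,s]},(a_j)_j)$. By
Lemma~\ref{mass} the functional $f\mapsto\int_{|t|>s}f\,d\nu$ has norm
at most $1$. The Hahn--Banach theorem yields a Borel function $u$ on
$[-s,s]$ with $|u|\le e^{-cn}$, and numbers $b_j$ with
$|b_j|\le e^{-nR}$, such that
\[
\int_{|t|>s}P_j\,d\nu=\int_{|t|\le s}uP_j\,d\nu+b_j\qquad\text{for all }j.
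\]
Set $h=u$ on $[-s,s]$ and $h=-1$ elsewhere. Then $\hat h(j)=-b_j$.
\end{proof}

\section{The Rate of the $k$-Point Bounds}\label{lift}

The next statement holds in every dimension. It shows that a bounded
solution of the linear program already satisfies the constraints on $k$
points.

\begin{theorem}\label{superposition}
Let $g=1+h$ be a Borel function on $[-1,1]$ with $g=0$ on $(s,1]$ and
$0\le g\le M$, where $M\ge1$. Suppose $\hat h(j)\ge-\lambda$ for all
$j\ge0$, where $\lambda>0$. Then, for every $k\ge2$,
\[
\SDP_k(n,s)\ge\frac1{\lambda M^{k-2}}.
\]
\end{theorem}

\begin{proof}
Put $N=1/(\lambda M^{k-2})$ and
$G(x_1,\dots,x_m)=\prod_{i<j}g(x_i\cdot x_j)$. The function $G$ is
nonnegative, and it vanishes unless the $x_i$ are distinct and form a
code. For a statistic $\Phi$ with coefficients $\phi$ define
\[
L(\Phi)=\sum_{m=0}^k\frac{N^m}{m!}\int\phi(\{x_1,\dots,x_m\})\,
G(x_1,\dots,x_m)\,d\sigma^m.
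\]
Then $L(1)=1$, $L(|C|)=N$, and $L$ is nonnegative on statistics of
kind~(a).

Let $\Phi$ be of kind (b). For $Q=\{z_1,\dots,z_q\}$ write
$Q_*=Q\cup\{*\}$ and $w(x)=\prod_ig(z_i\cdot x)$, so that
$0\le w\le M^{k-2}$. We sort the pairs $(x,y)$ according to which of
$x,y$ lie in $Q_*$ and whether $x=y$. This gives
$L(\Phi)=\frac{N^q}{q!}\int G(Q)J(Q)\,d\sigma^q$, where
\begin{align*}
J(Q)={}&\sum_{x,y\in Q_*}T_Q(x,y)
+2N\sum_{x\in Q_*}\int T_Q(x,y)w(y)\,d\sigma(y)\\
&+N\int T_Q(x,x)w(x)\,d\sigma(x)\\
&+N^2\iint T_Q(x,y)w(x)w(y)g(x\cdot y)\,d\sigma(x)\,d\sigma(y).
\end{align*}
To show $J(Q)\ge0$ we may take $T_Q(x,y)=\varphi(x)\varphi(y)$. Since
$g=1+h$,
\begin{align*}
J(Q)={}&\Big(\sum_{x\in Q_*}\varphi(x)+N\int\varphi w\,d\sigma\Big)^2
+N\int\varphi^2w\,d\sigma\\
&+N^2\iint(\varphi w)(x)\,h(x\cdot y)\,(\varphi w)(y)\,d\sigma(x)\,d\sigma(y).
\end{align*}
By the Funk--Hecke formula the last term is at least
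\[
-N^2\lambda\int\varphi^2w^2\,d\sigma
\ge-N^2\lambda M^{k-2}\int\varphi^2w\,d\sigma=-N\int\varphi^2w\,d\sigma.
\]
So $J(Q)\ge0$, and Lemma~\ref{weak} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose $R'\ge0$ with $R<R'<F(s)$, and take $c$ and $h$ from
Proposition~\ref{h} for $R'$. We apply Theorem~\ref{superposition} with
$\lambda=e^{-nR'}$ and $M=1+e^{-cn}$. For $k\le e^{cn}$ we have
$M^{k-2}\le3$, so $\SDP_k(n,s)\ge e^{nR'}/3\ge e^{nR}$ for large $n$.
The matching upper bound follows from \eqref{salmon} and \eqref{chain}.
\end{proof}

\begin{remark}
The function $g$ just used also vanishes on $[-1,-s)$. So the proof
applies unchanged to sets of lines with $|x\cdot y|\le s$. The even part
of a feasible polynomial for $\LP(n,s)$ is feasible for that problem,
and its value at $1$ is no larger. Hence the linear programming bound
and the $k$-point bounds for packings in real projective space have
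the same rate $F(s)$.
\end{remark}

\section{The Three-Point Bound at the Parameters of Tight Designs}\label{tight}

We fix $e\ge2$ and let $n\to\infty$. All implied constants depend only
on $e$.

Let $W=\sum_{j=0}^eh_j^nP_j$ and $N=W(1)$. Then $N$ is the number on
the right in Theorem~\ref{exact}, and it has order $n^e$. The kernel
$W(x\cdot y)$ reproduces the polynomials of degree at most $e$ on $\Sn$.
Hence $W$ is the orthogonal polynomial of degree $e$ for the measure
$(1-t)\,d\nu(t)$. Let $t_1<\dots<t_e=s_{n,e}$ be its zeros, put $t_0=1$,
and let $\ell_0,\dots,\ell_e$ be the Lagrange polynomials for these
$e+1$ nodes. Note that $\ell_0=W/N$. The Gauss--Radau formula
\begin{equation}\label{quad}
\int p\,d\nu=\sum_{i=0}^e\omega_ip(t_i)\qquad(\deg p\le2e)
\end{equation}
has positive weights $\omega_i=\int\ell_i\,d\nu$, with $\omega_0=1/N$.

Under $\nu$, the moments of $\sqrt n\,t$ tend to those of a standard
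Gaussian. So for $i\ge1$ the numbers $\sqrt n\,t_i$ and $\omega_i$ tend
to the nodes and the positive weights $\gamma_i$ of the Gauss--Hermite
formula with $e$ nodes. Moreover, $\ell_i$ converges coefficientwise,
as a polynomial in $\sqrt n\,t$, to the corresponding Lagrange
polynomial for those nodes.

Levenshtein's bound at $s_{n,e}$ equals $N$; it is given by the feasible
polynomial proportional to $W(t)^2/(t-t_e)$ (see \cite{Lev}). Thus
$\LP(n,s_{n,e})\le N$, and it remains to prove $\SDP_3(n,s_{n,e})\ge N$.

Let $x,y,z$ be independent uniform points, and put $u=x\cdot y$,
$v=x\cdot z$, $t=y\cdot z$. Then
\begin{equation}\label{split}
t=uv+\sqrt{(1-u^2)(1-v^2)}\;\xi,
\end{equation}
where $u,v,\xi$ are independent and $\xi$ is the inner product of two
uniform points of $S^{n-2}$. In particular $\E[t^b\mid u,v]$ is a
polynomial of degree at most $b$ in each of $u$ and $v$. Define
\[
\omega_{ijm}=\E[\ell_i(u)\ell_j(v)\ell_m(t)],\qquad
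\Gamma_m(u,v)=\E[\ell_m(t)\mid u,v].
\]
The numbers $\omega_{ijm}$ are symmetric in their three indices.

\begin{lemma}\label{weights}
For $0\le i,j,m\le e$ the following hold.

(i) $\omega_{ijm}=\omega_i\omega_j\Gamma_m(t_i,t_j)$ and
$\sum_m\omega_{ijm}=\omega_i\omega_j$.

(ii) $\omega_{ij0}=\delta_{ij}\omega_i/N$.

(iii) If $i,j,m\ge1$ and $n$ is large, then $\omega_{ijm}>0$.

(iv) If $p(u,t)$ has total degree at most $2e$, then
\[
\sum_{i,m}\omega_{ijm}\,p(t_i,t_m)=\omega_j\,\E[p(u,t)\mid v=t_j].
\]
\end{lemma}

\begin{proof}
(i) Apply \eqref{quad} in $u$ and in $v$, and use $\sum_m\ell_m=1$.

(ii) By the reproducing property, the average of
$\ell_j(x\cdot z)W(y\cdot z)$ over $z$ is $\ell_j(x\cdot y)$. Now use
\eqref{quad}.

(iii) By (i) and \eqref{split}, $\omega_{ijm}\to\gamma_i\gamma_j\gamma_m$.

(iv) Let $p=u^at^b$. If $a,b\le e$, interpolation is exact, and the left
side equals $\E[u^at^b\ell_j(v)]$. Since $\E[u^at^b\mid v]$ has degree at
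most $b$, the claim follows from \eqref{quad}. Otherwise, by symmetry,
we may assume $a>e$. Write $u^a=r(u)+(1-u)W(u)q(u)$ with $\deg r\le e$
and $\deg q=a-e-1$. The second summand vanishes at the nodes. For fixed
$v$, the polynomial $q(u)\E[t^b\mid u,v]$ has degree at most $e-1$, so
it is orthogonal to $(1-u)W(u)$. Thus neither side changes when $u^a$ is
replaced by $r(u)$, and we are in the first case.
\end{proof}

To control all degrees at once we use a uniform estimate. Laplace's
formula reads $P_l^n(c)=\E(c+i\sqrt{1-c^2}\,\zeta)^l$, where $\zeta$ is a
coordinate of a uniform point of $S^{n-2}$. The number being raised to
the power $l$ has modulus at most $1$. Hence
\begin{equation}\label{decay}
|P_l^n(c)|\le\E(c^2+\zeta^2)^{e+1/2}=O(n^{-e-1/2})
\quad\text{for }l>2e,\ c=O(n^{-1/2}),
\end{equation}
uniformly in $l$. The same holds for $P_l^{n-1}$.

As in \cite{BV}, we use the polynomials
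\[
Q_l(u,v,t)=\big((1-u^2)(1-v^2)\big)^{l/2}\,
P_l^{n-1}\Big(\frac{t-uv}{\sqrt{(1-u^2)(1-v^2)}}\Big).
\]
Put $d_i=(1-t_i^2)^{l/2}$, and define the symmetric matrix $M^l$ of
size $e\times e$ by
\[
M^l_{ij}=\frac1{d_id_j}\sum_{m=0}^e\omega_{ijm}Q_l(t_i,t_j,t_m),
\qquad1\le i,j\le e.
\]

\begin{proposition}\label{psd}
If $n$ is large, then $M^l\succeq0$ for every $l\ge1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{weights}(ii) we have
$M^l=\frac1N\operatorname{diag}(\omega_i)+A^l$, where $A^l$ collects the
terms with $m\ge1$. If $l>2e$, then $A^l=O(n^{-e-1/2})$ by
\eqref{decay}, and the diagonal part dominates.

Now let $1\le l\le2e$. For $0\le a\le2e-l$ apply
Lemma~\ref{weights}(iv) to $p=u^aQ_l(u,t_j,t)$. The conditional
expectation vanishes, because $\E P_l^{n-1}(\xi)=0$. The terms with
$i=0$ vanish too, because they require $m=j$ and $Q_l(1,v,v)=0$. So the
vectors $(d_it_i^a)_{i}$ with $0\le a\le2e-l$ lie in the kernel of
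$M^l$. If $2e-l\ge e-1$ they span $\R^e$, and $M^l=0$. We may therefore
assume $2e-l<e-1$.

In $P_l^{n-1}(c)$ the coefficient of $c^{l-2b}$ is $O(n^{-b})$. Also
\[
\sqrt n\,(t_m-ut_j)=\sqrt n\,t_m-u\sqrt n\,t_j,
\]
and $\sqrt n\,t_m$, $\sqrt n\,t_j$ are bounded for $j,m\ge1$. Hence
$n^{l/2}Q_l(u,t_j,t_m)$ is a polynomial in $u$ of bounded degree with
bounded coefficients. The same is true of $\Gamma_m(u,t_j)$, by
\eqref{split}, since $\sqrt n\,\xi$ has bounded moments and its odd
moments vanish. So Lemma~\ref{weights}(i) gives
\[
A^l_{ij}=\frac{\omega_i\omega_j}{d_id_j}\,n^{-l/2}\sum_a\beta_{aj}t_i^a,
\qquad\beta_{aj}=O(1),
\]
where the sum has a bounded number of terms. Those with $a>2e-l$
contribute $O(n^{-e-1/2})$.

Every vector of $\R^e$ is the sum of a vector in the span of the kernel
vectors above and a vector $\eta$ satisfying
\[
\sum_{i=1}^e\frac{\omega_i}{d_i}\,t_i^a\eta_i=0
\qquad\text{for }0\le a\le2e-l.
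\]
Indeed, the pairing of the kernel vectors with these linear forms is the
Gram matrix $(\sum_{i\ge1}\omega_it_i^{a+b})_{a,b}$, which is
nonsingular. For such $\eta$ the terms with $a\le2e-l$ drop out of
$\eta^tA^l\eta$, and
\[
\eta^tM^l\eta=\frac1N\sum_i\omega_i\eta_i^2+O(n^{-e-1/2})\,|\eta|^2\ge0.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
Let $\E_i$ denote the average over pairs with inner product $t_i$. Let
$\E_{ijm}$ denote the average over triples with
$(u,v,t)=(t_i,t_j,t_m)$. For $i,j,m\ge1$ and large $n$, such pairs and
triples exist and are codes. Define
\[
L(\Phi)=\phi(\emptyset)+N\int\phi(\{x\})\,d\sigma
+\frac{N^2}2\sum_{i\ge1}\omega_i\E_i\phi
+\frac{N^3}6\sum_{i,j,m\ge1}\omega_{ijm}\E_{ijm}\phi.
\]
Then $L(1)=1$ and $L(|C|)=N$. By Lemma~\ref{weights}(iii), $L$ is
nonnegative on statistics of kind (a). For kind (b) we test the kernels
$\varphi(y)\varphi(z)$. By $\omega_0=1/N$ and Lemma~\ref{weights}(ii),
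the terms in which points coincide are accounted for exactly by letting
the indices also take the value $0$.

Let $q=0$, and let $\varphi_l$ be the harmonic components of $\varphi$
on the sphere. The value of $L$ is
\[
\big(\varphi(*)+N\varphi_0\big)^2
+N^2\sum_{l\ge1}\Big(\sum_{i=0}^e\omega_iP_l(t_i)\Big)\|\varphi_l\|^2.
\]
The inner sum is zero for $l\le2e$ by \eqref{quad}. For $l>2e$ it is
$1/N+O(n^{-e-1/2})>0$ by \eqref{decay}.

Let $q=1$. The value of $L$ is $N$ times the average, over $Q=\{x\}$,
of the expressions
\[
\varphi(*)^2+2N\varphi(*)\sum_{i\ge0}\omega_i\E_i[\varphi(y)\mid x]
+N^2\sum_{i,j,m\ge0}\omega_{ijm}\E_{ijm}[\varphi(y)\varphi(z)\mid x],
\]
where we omit the terms with $\omega_{ijm}=0$. For $i\ge1$ identify
$\{y:x\cdot y=t_i\}$ with the unit sphere of $x^\perp$, and let
$\varphi_{i,l}$ be the harmonic components of $\varphi$ there. Put
$\varphi_{0,0}=\varphi(x)$. By the Funk--Hecke formula on $S^{n-2}$ and
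Lemma~\ref{weights}(i), the expression equals
\[
\Big(\varphi(*)+N\sum_{i\ge0}\omega_i\varphi_{i,0}\Big)^2
+N^2\sum_{l\ge1}\sum_{i,j\ge1}M^l_{ij}\,
\langle\varphi_{i,l},\varphi_{j,l}\rangle .
\]
This is nonnegative by Proposition~\ref{psd}. Lemma~\ref{weak} gives
$\SDP_3(n,s_{n,e})\ge N$, and \eqref{chain} completes the proof.
\end{proof}

\begin{corollary}
For fixed $e\ge3$ and large $n$ we have
$A(n,s_{n,e})<\SDP_3(n,s_{n,e})$.
\end{corollary}

\begin{proof}
A code of size $N$ would attain Levenshtein's bound, so all its inner
products would be zeros of $W$. An $e$-distance set of size $N$ is a
tight $2e$-design \cite{DGS}, and these do not exist \cite{BD}.
\end{proof}

\end{document}
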